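\documentclass[a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\E}{\mathbf E}
\newcommand{\D}{\mathcal D}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\cor}{cor}
\DeclareMathOperator{\adv}{adv}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\sign}{sign}

\title{Gaussian phase retrieval near the information-theoretic limit\\ is as hard as worst-case lattice problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Convex relaxations and benign nonconvex formulations solve phase retrieval in $\R^d$ from a constant multiple of $d$ Gaussian measurements. If computation is free, $d+1$ measurements suffice. We show that no polynomial-time method that tolerates noise reaches this limit, under the learning-with-errors assumption, which follows from the quantum hardness of worst-case lattice problems. Take $d+cd/\log d$ measurements with noise level $d^{-C}$, where $C$ is a large constant. Exhaustive search then recovers the signal almost exactly, but every polynomial-time estimator has squared correlation at most $q_*+O(\sqrt c)$ with it. Here $q_*\approx0.48$ is the root of an explicit equation. Approximate message passing attains $q_*$, so as $c\to0$ the bound determines the best accuracy possible in polynomial time. The proof shows that a very precise Gaussian measurement is worth only logarithmically many bits to an efficient algorithm. The same argument shows that recovering a $k$-sparse signal takes $\Omega(k\log d/\log k)$ Gaussian measurements in polynomial time, although $O(k)$ determine it.
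\end{abstract}

\section{Introduction and result highlights}

This paper asks how many measurements an efficient algorithm needs for phase retrieval. We work in the standard real Gaussian model
\begin{equation}\label{eq:model}
y_i=\ip{a_i}{x_*}^2+\xi_i,\qquad i=1,\dots,n,
\end{equation}
where $a_i\sim N(0,I_d)$, $\xi_i\sim N(0,\eta^2)$ and $x_*\sim N(0,I_d/d)$ are independent. An estimator sees the pairs $(a_i,y_i)$ and returns a unit vector $\hat x$. We measure its accuracy by the squared correlation
\[
\cor(\hat x,x_*)=\ip{\hat x}{x_*}^2/\|x_*\|^2 .
\]
A lower bound for a random signal is also a lower bound for the worst signal.

Many tractable methods succeed when $n\ge Cd$ for a large constant $C$. One is the semidefinite program PhaseLift \cite{CL}. Another is local search on an overparametrized least-squares problem, whose landscape McRae \cite{McR} showed to be benign. Such results are called sample-optimal because they are within a constant factor of the information-theoretic limit, which is $n=d+1$ for vanishing noise. It is natural to hope that a better loss or a better relaxation would remove the factor.

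Two lines of work point in opposite directions.
\begin{itemize}
\item Approximate message passing (AMP) recovers the signal only for $n/d$ above about $1.13$, and it is conjectured that no efficient noise-tolerant method does better \cite{BKMMZ}. Optimality of AMP has been proved within restricted classes of algorithms, such as first-order methods \cite{CMW}.
\item Lattice basis reduction recovers the signal in polynomial time from $n=d+1$ measurements when the noise is $\exp(-\poly(d))$ \cite{AHSS,SZB}. So the restricted lower bounds do not extend to all algorithms unless noise is taken into account.
\end{itemize}
To our knowledge, no standard complexity assumption was known to imply a gap between statistical and polynomial-time recovery in the model \eqref{eq:model}. We prove such a gap, and we determine the best polynomial-time accuracy inside it.

\subsection{The hardness assumptions}

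The \emph{learning with errors} (LWE) problem has a dimension $\kappa$ and a modulus $Q$. Let $P\in\Z_Q^{N\times\kappa}$, $s\in\Z_Q^\kappa$ and $v\in\Z_Q^N$ be uniform. Let $e\in\Z^N$ have independent $N(0,\kappa)$ entries rounded to the nearest integer. The task is to distinguish $(P,Ps+e\bmod Q)$ from $(P,v)$. We write $\adv(\kappa,Q,T)$ for the largest distinguishing advantage of a randomized circuit of size $T$, over all $N\le T$.

\begin{assumption}[Polynomial LWE]\label{as:poly}
For every $C$, all large $\kappa$ and all $Q\le\kappa^C$, we have $\adv(\kappa,Q,\kappa^C)\le\kappa^{-C}$.
\end{assumption}

\begin{assumption}[Subexponential LWE]\label{as:sub}
For every $\gamma<1$ there is $\delta>0$ such that, for all large $\kappa$ and all $Q\le2^{\kappa^\gamma}$, we have $\adv(\kappa,Q,2^{\kappa^\delta})\le2^{-\kappa^\delta}$.
\end{assumption}

An efficient LWE distinguisher gives an efficient quantum algorithm for the worst-case lattice problems GapSVP and SIVP in dimension $\kappa$, with approximation factor $\tilde O(\sqrt\kappa\,Q)$ \cite{Reg,PRS}. Assumption~\ref{as:poly} therefore holds unless polynomial-size quantum circuits can approximate these problems within a polynomial factor. Both assumptions are standard in cryptography.

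\subsection{The best accuracy in polynomial time}

For independent standard normal variables $g,g'$, define
\begin{equation}\label{eq:K}
K(q)=\E\bigl[g^2\sech(\sqrt q\,gg')\bigr],\qquad 0\le q\le1 .
\end{equation}
The equation $K(q)=\sqrt{1-q}$ has exactly one root $q_*$ in $(0,1)$ (Lemma~\ref{lem:scalar}). Numerical quadrature gives $q_*\approx0.48$; the proofs do not use this value.

\begin{theorem}\label{thm:main}
There is a universal constant $c_1$ such that the following holds. Fix $c>0$. Consider the model \eqref{eq:model} with $0<\eta\le1$ and
\[
n=d+m,\qquad 1\le m\le\frac{cd}{\log d}.
\]
Suppose that one of the following conditions holds:
\begin{enumerate}
\item Assumption~\ref{as:poly} holds, and $m\log(1/\eta)\le Cd$ for some constant $C$, however large.
\item Assumption~\ref{as:sub} holds, and $m\log(1/\eta)\le d^{3/2-\delta}$ for some constant $\delta\in(0,1/2)$.
\end{enumerate}
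Then every polynomial-time estimator satisfies
\[
\limsup_{d\to\infty}\E\cor(\hat x,x_*)\le q_*+c_1\sqrt c .
\]
\end{theorem}

The obstacle is purely computational, as the following elementary result shows.

\begin{theorem}\label{thm:it}
Consider the model \eqref{eq:model} with $n=d+m$, $1\le m\le d$, $\eta\le d^{-60}$ and $m\log(1/\eta)\ge2d$. An exhaustive search over $2^d$ sign patterns returns a vector $\bar x$ with $\min_\pm\|\bar x\pm x_*\|\le\eta d^3$, with probability tending to one.
\end{theorem}

Both theorems apply, under Assumption~\ref{as:poly} alone, in each of these settings:
\begin{itemize}
\item $n=d+\lfloor cd/\log d\rfloor$ and $\eta=d^{-C}$, for any $c>0$ and any $C\ge\max\{60,3/c\}$.
\item $n=d+1$ and $\eta=e^{-Cd}$, for any $C\ge2$. Thus polynomial-time recovery at $n=d+1$, as in \cite{AHSS,SZB}, needs noise smaller than every exponential $e^{-Cd}$.
\end{itemize}

The constant $q_*$ cannot be lowered. It is the nontrivial fixed point of the state evolution of AMP at $n/d=1$ (see Section~\ref{sec:amp}). Spectral methods have positive correlation with the signal when $n/d>1/2$ \cite{MM}, and AMP started from a spectral estimate follows its state evolution \cite{MV}. Hence AMP reaches any accuracy below $q_*$ when the noise vanishes. In particular, if $m=o(d/\log d)$ and both theorems apply, the optimal accuracy is exactly $q_*$ in polynomial time and $1$ with unlimited time.

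Theorem~\ref{thm:main} places no restriction on the form of the algorithm. It covers every convex relaxation of polynomial size. It also covers every nonconvex objective, at every search rank, for which the relevant approximate critical points can be computed in polynomial time. Since AMP succeeds with $m\approx0.13d$, the theorem determines up to a logarithm the number of excess measurements that such methods need.

\subsection{Sparse signals}

For an unstructured signal, the gap concerns the excess $n-d$. For a sparse signal, the same reduction gives an unbounded ratio between the two sample complexities. The result holds even if the signs are observed.

\begin{theorem}\label{thm:sparse}
Suppose Assumption~\ref{as:sub} holds. There is a constant $c_2$ such that the following is true. Fix $\varepsilon\in(0,1)$ and $C\ge1$, and let $(\log d)^{c_2}\le k\le\sqrt d$. Let $x_*$ be uniform among the unit vectors with $k$ nonzero entries equal to $\pm k^{-1/2}$. Observe
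\[
y_i=\phi(\ip{a_i}{x_*})+\xi_i,\qquad i=1,\dots,n,
\]
with $a_i,\xi_i$ as in \eqref{eq:model}, $\eta=d^{-C}$, and either $\phi(t)=t^2$ or $\phi(t)=t$. If
\[
n\le\frac{\varepsilon}{100}\cdot\frac{k\log d}{\log k},
\]
then every polynomial-time estimator has $\limsup\E\cor(\hat x,x_*)\le\varepsilon$. In contrast, exhaustive search finds $\pm x_*$ from $\lceil6k/C\rceil$ measurements with probability tending to one.
\end{theorem}

For linear measurements, the Lasso succeeds with $O(k\log d)$ measurements \cite{Wai}. Theorem~\ref{thm:sparse} shows that this is optimal in polynomial time up to a factor $\log k$. For polylogarithmic sparsity that factor is $\log\log d$.

\subsection{Potential future directions}

We do not reach the whole conjectured hard phase $1<n/d<1.13$. Our reduction gives away about $\log d$ bits for each excess measurement, and only $O(d)$ bits are missing after $d$ measurements. A constant ratio $n/d>1$ appears to need a different idea.

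The proof also relies on the missing phases being discrete. It does not cover complex signals or matrices of higher rank.

\subsection{Paper outline and additional notation}

Section~\ref{sec:related} reviews earlier work. Section~\ref{sec:reduction} gives the reduction from LWE. Section~\ref{sec:info} shows that $d$ exact measurements and a few extra bits do not allow accuracy much above $q_*$. Section~\ref{sec:proofs} proves the three theorems.

Logarithms are natural and limits are taken as $d\to\infty$. We write $H$ for Shannon entropy, $h$ for differential entropy, $I$ for mutual information, and $s_{\min}$ for the smallest singular value.

Estimators are randomized circuits that read polynomially many bits of each input. We describe the reduction in real arithmetic. The relevant densities and condition numbers are at most $\exp(\poly(d))$, outside an event of vanishing probability. Carrying it out with polynomially many bits therefore changes all probabilities by $o(1)$.

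\section{Additional background and related work}\label{sec:related}

\subsection{Tractable methods for phase retrieval}

Benign landscapes for the quartic loss were first established in \cite{SQW}, with logarithmic oversampling. McRae \cite{McR} reached a linear number of measurements by overparametrizing, and later treated the amplitude loss \cite{McR2}. Recent work studies coded diffraction patterns \cite{CJWX} and counts critical points in the proportional regime \cite{MBB}. These papers analyze particular objectives. The asymptotic Bayes error for Gaussian generalized linear models, and its comparison with AMP, are due to \cite{BKMMZ}.

\subsection{Hardness of Gaussian estimation problems}

Lattice assumptions imply hardness for learning Gaussian mixtures \cite{BRST,GVV22} and periodic neurons \cite{SZB}. Those problems are periodic by construction, while \eqref{eq:model} is not. Lattice assumptions also imply hardness for finding near-kernel integer vectors of a Gaussian matrix \cite{VV,BRVV}, a search problem with many solutions.

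For sparse linear regression, \cite{GVV24} proves hardness for ill-conditioned designs, and for nearly isotropic Gaussian designs when the signal is not identifiable. Theorem~\ref{thm:sparse} concerns the identifiable isotropic case, for which \cite{GZ} gives geometric evidence of a gap. For sparse phase retrieval at low signal-to-noise ratio, a gap follows from a variant of the planted clique conjecture \cite{BB}.

\subsection{Origins of the techniques}

Replacing a uniform matrix by an indistinguishable one that loses information is the ``lossy'' method from cryptography \cite{GKPV,AKPW,MP}. Lifting points of the torus to Gaussian vectors is used in \cite{GVV22,VV}, and our sampler is the convolution sampler of \cite{Pei}. The link between digit expansions and LWE appears in \cite{LPS}. Proving optimality of message passing by matching the areas under two error curves is an idea from coding theory \cite{MMU}; see also \cite{RP}.

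Our contribution is to apply the lossy method to a lattice built from the first $d$ measurements, and to combine it with an area argument that survives the leaked information.

\section{Precise measurements reveal few bits}\label{sec:reduction}

The following lemma underlies both hardness results. It says that, for a signal in a known lattice, an efficient algorithm with precise Gaussian measurements does no better than an unlimited algorithm with a short advice string.

\begin{lemma}\label{lem:red}
Let $(\D,\sigma)$ be a random pair that can be sampled in polynomial time, with $\sigma\in\{0,\pm1\}^d$ and $1\le\|\sigma\|_1\le R\le d$. Let $x=M\sigma$, where the invertible matrix $M$ is computed from $\D$ in polynomial time. Suppose that, for some $\Gamma\ge1$, we have $s_{\min}(M)\ge1/\Gamma$ and $\|x\|\le2$ with probability $1-o(1)$.

For $j=1,\dots,m$, where $1\le m\le d$, let $y_j=\phi(\ip{a_j}x)+\xi_j$. Here $\phi(t)$ is $t^2$ or $t$, and $a_j\sim N(0,I_d)$ and $\xi_j\sim N(0,\eta^2)$ are independent of each other and of $(\D,\sigma)$. Let $\kappa,Q,L$ be positive integers with $Q^L\ge d^2/\eta$ and $\kappa,L,\log Q\le\poly(d)$. Set
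\[
\Lambda=\kappa\log Q+7mL\log D,\qquad D=\max\{R,\Gamma,\kappa,\log d\}.
\]
Then, for every estimator $\hat x(\D,a,y)$ of size $T$, there exist
\begin{itemize}
\item a random variable $\Omega$ that is conditionally independent of $\sigma$ given $\D$,
\item a random variable $U$ that takes at most $e^\Lambda$ values, and
\item a unit vector $\tilde x$ that is a function of $(\D,\Omega,U)$,
\end{itemize}
such that
\[
\E\cor(\hat x,x)\le\E\cor(\tilde x,x)+mL\adv(\kappa,Q,T+\poly(d))+o(1).
\]
\end{lemma}

\begin{proof}
Set $r=\log d$, $\tau=1/(\Gamma r)$ and $\Sigma=M^TM/\tau^2$. If $s_{\min}(M)<1/\Gamma$, the construction below simply returns $a_j=0$. Otherwise $\Sigma\succeq r^2I_d$.

\emph{Step 1: building a measurement vector from digits.}
Given $v_1,\dots,v_L\in\{0,\dots,Q-1\}^d$, draw $u_0$ uniformly from $[0,1)^d$ and put
\[
u=\sum_{l=1}^LQ^{-l}v_l+Q^{-L}u_0\in[0,1)^d .
\]
Draw $g\sim N(0,\Sigma-r^2I_d)$. Independently for each $i$, choose $b_i\in u_i+\Z$ with probability proportional to $\exp(-(b_i-g_i)^2/2r^2)$. Return $a=\tau M^{-T}b$. This takes polynomial time and does not use $\sigma$. By construction,
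\begin{equation}\label{eq:lift}
\ip ax=\tau\ip b\sigma,\qquad b-u\in\Z^d .
\end{equation}

Suppose that the digits are uniform. Then $u$ is uniform on $[0,1)^d$. Writing $\gamma_r$ for the $N(0,r^2)$ density, the density of $b_i$ given $g$ is
\[
\frac{\gamma_r(b_i-g_i)}{\sum_{\ell\in\Z}\gamma_r(b_i-g_i+\ell)} .
\]
By Poisson summation, the denominator is within $3e^{-2\pi^2r^2}$ of $1$. Hence the law of $b$ is within total variation distance $O(de^{-2\pi^2r^2})$ of $N(0,\Sigma)$. The law of $a$ is equally close to $N(0,I_d)$.

\emph{Step 2: switching to LWE digits.}
Consider the following experiment. Sample $(\D,\sigma)$. Build $a_1,\dots,a_m$ by Step 1 from digit vectors $v_{jl}$, where $j\le m$ and $l\le L$. Form $y_1,\dots,y_m$ and run $\hat x$. Output $1$ with probability $\cor(\hat x,x)\mathbf 1_{\mathcal E}$, where
\[
\mathcal E=\Bigl\{s_{\min}(M)\ge1/\Gamma,\ \ \max_j|\ip{a_j}x|\le\log d\Bigr\}.
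\]
The experiment has size $T+\poly(d)$. With uniform digits, Step 1 and a Gaussian tail bound show that it outputs $1$ with probability $\E\cor(\hat x,x)-o(1)$.

Now take instead
\begin{equation}\label{eq:digits}
v_{jl}=Ps_{jl}+e_{jl}\bmod Q,
\end{equation}
with one uniform matrix $P\in\Z_Q^{d\times\kappa}$ and independent LWE secrets and errors. Replace the $mL$ digit vectors one at a time. Each replacement is an LWE challenge, since the other digit vectors can be generated from $P$. So the probability of outputting $1$ changes by at most $mL\adv(\kappa,Q,T+\poly(d))$. From now on we use the digits \eqref{eq:digits}.

\emph{Step 3: the advice.}
Let $\Omega$ collect all the randomness in the experiment other than $(\D,\sigma)$, including $P$, the secrets, the errors, the noise and the coins of $\hat x$. It is conditionally independent of $\sigma$ given $\D$. With probability $1-o(1)$, all entries of all $e_{jl}$ are at most $\sqrt\kappa\log d$ in absolute value. Call this event $\mathcal E'$. Outside $\mathcal E\cap\mathcal E'$, let $U$ be a failure symbol. On $\mathcal E\cap\mathcal E'$, let $U$ record the following.
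\begin{enumerate}
\item The vector $U_0=P^T\sigma\bmod Q$. It takes $Q^\kappa$ values.
\item For each $(j,l)$, the integer $\ip{v_{jl}}\sigma$. It lies in $[-RQ,RQ]$ and is congruent to $\ip{s_{jl}}{U_0}+\ip{e_{jl}}\sigma$ modulo $Q$. Given $\Omega$ and $U_0$, it therefore belongs to a known list of at most $(2R+1)(2R\sqrt\kappa\log d+1)\le9D^{7/2}$ integers. We record its position in the list.
\item For each $j$, the integer $N_j=\ip{b_j-u_j}\sigma$. By \eqref{eq:lift}, $|N_j|\le\Gamma\log^2d+R$, so it takes at most $5D^3$ values.
\end{enumerate}
Since $D\to\infty$, the total number of values of $U$ is at most $e^\Lambda$ for large $d$.

\emph{Step 4: simulating the measurements.}
On $\mathcal E\cap\mathcal E'$, we can compute from $(\D,\Omega,U)$ the numbers
\[
\hat z_j=\tau\Bigl(N_j+\sum_{l=1}^LQ^{-l}\ip{v_{jl}}\sigma\Bigr).
\]
By \eqref{eq:lift}, $|\hat z_j-\ip{a_j}x|\le RQ^{-L}\le\eta/d$. Put $\hat y_j=\phi(\hat z_j)+\xi_j$ and $\tilde x=\hat x(\D,a,\hat y)$. On failure, let $\tilde x$ be any fixed unit vector.

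Condition on everything except $\xi$. On $\mathcal E\cap\mathcal E'$, the vectors $y$ and $\hat y$ are Gaussian with covariance $\eta^2I_m$, and their means are at distance at most $3\sqrt m\,\eta\log d/d=o(\eta)$. Their total variation distance is thus $o(1)$. It follows that the experiment outputs $1$ with probability at most $\E\cor(\tilde x,x)+o(1)$. Together with Step 2, this proves the lemma.
\end{proof}

\section{Estimation from $d$ exact measurements and advice}\label{sec:info}

In this section there is no limit on computation. Let $X=\sqrt d\,x_*\sim N(0,I_d)$, and let $A$ be the $d\times d$ matrix with rows $a_1,\dots,a_d$. Put
\begin{equation}\label{eq:base}
z=AX/\sqrt d,\qquad w_i=|z_i|,\qquad\sigma_i=\sign z_i,\qquad\D=(A,w).
\end{equation}
Given $\D$, the variables $X$ and $\sigma$ determine each other.

\begin{lemma}\label{lem:info}
Let $V$ be any random variable with $I(X;V\mid\D)\le\theta d+o(d)$, and let the unit vector $\tilde x$ be a function of $(\D,V)$. If $\rho=\limsup\E\cor(\tilde x,X)$ exceeds $q_*$, then
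\[
\int_{q_*}^\rho\Bigl(\frac{K(q)}{\sqrt{1-q}}-1\Bigr)dq\le2\theta .
\]
In particular, $\rho\le q_*+c_0\sqrt\theta$ for a universal constant $c_0$.
\end{lemma}

The proof uses the auxiliary observation
\[
S_t=\sqrt t\,X+W,\qquad t>0,
\]
where $W\sim N(0,I_d)$ is independent of everything else. The entropy of the signs is half the area under the curve of optimal mean-square error as a function of $t$. AMP bounds this curve from above. We will show that the entropy is at least half the area under the AMP curve. A few bits of advice remove little entropy, so they cannot lower the curve much.

We use the I-MMSE identity \cite{GSV}: if $Y$ has finite second moment, $G$ is an independent standard Gaussian vector and $Y_t=\sqrt t\,Y+G$, then
\[
\frac d{dt}I(Y;Y_t)=\frac12\E\|Y-\E[Y\mid Y_t]\|^2 .
\]

\subsection{The scalar channel}

For $q\in(0,1)$, let $\omega\sim N(0,q)$ and $\zeta=\omega+\sqrt{1-q}\,g$, with $g$ an independent standard normal variable. Define
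\[
\mu(q)=\frac{\E\operatorname{Var}(\zeta\mid|\zeta|,\omega)}{1-q},\qquad
\mathcal H(q)=H(\sign\zeta\mid|\zeta|,\omega),\qquad
\psi(q)=h(|\zeta|\mid\omega).
\]
For $\alpha\in[0,1]$ and $t\ge0$, define also
\[
\Delta_{\alpha,t}(q)=\alpha K(q)+\frac{1-\alpha}{\sqrt{1-q}}-(1+t)\sqrt{1-q}.
\]

\begin{lemma}\label{lem:scalar}
We have
\begin{equation}\label{eq:scalar}
\mu(q)=\sqrt{1-q}\,K(q),\qquad
\psi(q)=\tfrac12\log\bigl(2\pi e(1-q)\bigr)-\mathcal H(q),\qquad
\psi'(q)=-\frac{1-\mu(q)}{2(1-q)} .
\end{equation}
The function $\Delta_{\alpha,t}$ is strictly convex on $[0,1)$. If $t>0$, it has a unique root $q(\alpha,t)\in(0,1)$, which is continuously differentiable in $(\alpha,t)$. The function $\Delta_{1,0}$ has a unique root $q_*$ in $(0,1)$. In each case the function is negative between $0$ and the root, positive after the root, and has positive derivative at the root.
\end{lemma}

\begin{proof}
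The posterior variance of $\zeta$ is $\zeta^2\sech^2(\zeta\omega/(1-q))$. The joint density of $(\zeta,\omega)$ is
\[
\frac1{2\pi\sqrt{q(1-q)}}\exp\Bigl(-\frac{\zeta^2}{2(1-q)}-\frac{\omega^2}{2q(1-q)}+\frac{\zeta\omega}{1-q}\Bigr).
\]
Averaging over $\omega\mapsto-\omega$ replaces the last exponential factor by a hyperbolic cosine. The substitution $\zeta=\sqrt{1-q}\,g$, $\omega=\sqrt{q(1-q)}\,g'$ then gives the formula for $\mu$.

The formula for $\psi$ is the chain rule $h(\zeta\mid\omega)=\psi(q)+\mathcal H(q)$. Given $|\zeta|$, the variable $\omega$ is a Gaussian observation of $\sign\zeta$ with signal-to-noise ratio $\zeta^2q/(1-q)$. The I-MMSE identity gives $\mathcal H'(q)=-\mu(q)/(2(1-q))$, and the formula for $\psi'$ follows.

The product formula
\[
\sech\sqrt u=\prod_{j\ge1}\Bigl(1+\frac{4u}{(2j-1)^2\pi^2}\Bigr)^{-1}
\]
shows that $\sech\sqrt u$ is log-convex in $u$. So $K$ is convex, and $\Delta_{\alpha,t}$ is strictly convex. We have $\Delta_{\alpha,t}(0)=-t$, and $\Delta_{\alpha,t}$ is positive near $q=1$. Also $K'(0)=-3/2$, so $\Delta_{1,0}'(0)=-1$. The claims about roots and signs follow from convexity. Smoothness follows from the implicit function theorem.
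\end{proof}

We abbreviate $q_t=q(1,t)$. Thus $K(q_t)=(1+t)\sqrt{1-q_t}$.

\subsection{The accuracy attained by message passing}\label{sec:amp}

\begin{lemma}\label{lem:amp}
Fix $\alpha\in[0,1]$, $t>0$ and $\varepsilon>0$. There are $q\in(0,1)$ with $q>q(\alpha,t)-\varepsilon$ and estimators $\hat X$, depending only on $S_t$ and $(a_i,w_i)_{i\le\alpha d}$, such that $\|\hat X\|\le2\sqrt d$ and
\begin{equation}\label{eq:calibrated}
\|\hat X\|^2/d\to q,\qquad\ip{\hat X}X/d\to q\qquad\text{in probability.}
\end{equation}
\end{lemma}

\begin{proof}
Start from $\hat X=\sqrt t\,S_t/(1+t)$, which satisfies \eqref{eq:calibrated} with $q=t/(1+t)$. This settles the case $\alpha=0$.

For $\alpha>0$ we use the state evolution theorem for generalized AMP \cite{JM}; see also \cite[Sec.~4]{FVRS}, and \cite{CMW} for the formulation with side information. In the present setting it states the following. Suppose that an iterate obtained in finitely many steps with Lipschitz nonlinearities satisfies \eqref{eq:calibrated}. Let the next step apply a nonzero Lipschitz function $f(\omega,|\zeta|)$ to the Onsager-corrected fitted values and the magnitudes. Its output is asymptotically a coordinatewise Gaussian observation of $X$, with noise independent of $(X,S_t)$ and signal-to-noise ratio
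\[
\alpha\frac{(\E ff_q)^2}{\E f^2},\qquad\text{where}\quad f_q=\frac{\E[\zeta\mid|\zeta|,\omega]-\omega}{1-q}.
\]
Here convergence means convergence of empirical averages of pseudo-Lipschitz test functions.

Combine this observation with $S_t$ by the linear posterior mean. The new iterate satisfies \eqref{eq:calibrated} with the value $q^+$ given by
\[
\frac1{1-q^+}=1+t+\alpha\frac{(\E ff_q)^2}{\E f^2}.
\]
Lipschitz functions are dense in $L^2$. So the last term can be made arbitrarily close to $\alpha\E f_q^2=\alpha(1-\mu(q))/(1-q)$. With this limiting value, $q^+>q$ exactly when $\Delta_{\alpha,t}(q)<0$.

If the supremum $\bar q$ of the attainable values were below $q(\alpha,t)$, then $\Delta_{\alpha,t}(\bar q)<0$. By continuity, one more step from a value close to $\bar q$ would exceed $\bar q$, a contradiction. Finally, projecting $\hat X$ onto the ball of radius $2\sqrt d$ does not affect \eqref{eq:calibrated}.
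\end{proof}

With $t=0$ and $\alpha=1$, the same recursion climbs toward $q_*$ from any smaller positive value. This is the fixed point mentioned in the introduction.

\subsection{The entropy of the signs}

\begin{lemma}\label{lem:entropy}
For every $t>0$,
\[
\liminf\frac1dH(\sigma\mid\D,S_t)\ge\frac12\int_t^\infty(1-q_u)\,du .
\]
\end{lemma}

\begin{proof}
The chain rule gives
\begin{equation}\label{eq:chain}
H(\sigma\mid\D,S_t)=h(z\mid A,S_t)-h(w\mid A,S_t).
\end{equation}
Given $(A,S_t)$, the vector $z$ is Gaussian with covariance $AA^T/(d(1+t))$. The determinant of $AA^T$ is a product of independent $\chi^2_1,\dots,\chi^2_d$ variables, so $\E\log\det(AA^T/d)=-d+O(\log d)$. Therefore
\begin{equation}\label{eq:hz}
\frac1dh(z\mid A,S_t)\to\frac12\log\frac{2\pi e}{1+t}-\frac12 .
\end{equation}

We bound the second term in \eqref{eq:chain} by predicting each magnitude from the earlier ones. Fix $\alpha<1$ and take $\hat X$ and $q$ from Lemma~\ref{lem:amp}. For $i>\alpha d$, put $\omega_i=\ip{a_i}{\hat X}/\sqrt d$. Let $p_q(\cdot\mid\omega)$ be the density of $|\zeta|$ given $\omega$ in the scalar channel. Entropy is at most cross-entropy, so
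\[
h(w_i\mid w_1,\dots,w_{i-1},A,S_t)\le-\E\log p_q(w_i\mid\omega_i).
\]
The vector $a_i$ is independent of $(X,\hat X)$. Hence, given $(X,\hat X)$, the pair $(z_i,\omega_i)$ is centered Gaussian. Its covariance converges to that of $(\zeta,\omega)$ by \eqref{eq:calibrated}, and is uniformly integrable. The function $\log p_q$ is continuous with at most quadratic growth. So the right-hand side, which does not depend on $i$, tends to $\psi(q)$.

The function $\psi$ is continuous and decreasing. Let $\varepsilon\to0$ in Lemma~\ref{lem:amp}, apply the bound on each interval of a partition of $[0,1]$, and refine the partition. We obtain
\begin{equation}\label{eq:hw}
\limsup\frac1dh(w\mid A,S_t)\le\int_0^1\psi(q(\alpha,t))\,d\alpha .
\end{equation}

To evaluate the integral, define
\[
F(\alpha,t,q)=\alpha\psi(q)+\frac12\Bigl[(1+t)(1-q)-1-\log\bigl((1+t)(1-q)\bigr)\Bigr].
\]
By \eqref{eq:scalar}, $\partial_qF=\Delta_{\alpha,t}(q)/(2\sqrt{1-q})$, which vanishes at $q=q(\alpha,t)$. Since $q(0,t)=t/(1+t)$, we have $F(0,t,q(0,t))=0$. Differentiating along $q(\alpha,t)$ shows that the integral in \eqref{eq:hw} equals $F(1,t,q_t)$.

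By \eqref{eq:chain}--\eqref{eq:hw}, the lower limit in the statement is at least
\[
G(t):=\frac12\log\frac{2\pi e}{1+t}-\frac12-F(1,t,q_t)=\mathcal H(q_t)-\frac{(1+t)(1-q_t)}2 .
\]
The first expression and $\partial_qF=0$ give $G'(t)=-(1-q_t)/2$. Since $K\le1$, we have $1-q_t\le(1+t)^{-2}$. The second expression then gives $G(t)\to0$ as $t\to\infty$. Thus $G(t)=\frac12\int_t^\infty(1-q_u)\,du$.
\end{proof}

\subsection{The effect of advice}

\begin{proof}[Proof of Lemma~\ref{lem:info}]
Pass to a subsequence along which $\E\cor(\tilde x,X)\to\rho$. Define
\[
\mathsf m_d(u)=\frac1d\E\bigl\|X-\E[X\mid\D,V,S_u]\bigr\|^2\le1 .
\]
We have two upper bounds on this error. Lemma~\ref{lem:amp} with $\alpha=1$ gives $\limsup\mathsf m_d(u)\le1-q_u$. The estimator $\ip{\tilde x}{S_u}\tilde x/\sqrt u$ has mean-square error $d-\E\ip{\tilde x}X^2+1/u$, and $\|X\|^2/d\to1$ in $L^1$. Hence
\begin{equation}\label{eq:mmse}
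\limsup\mathsf m_d(u)\le\min\{1-q_u,\,1-\rho\}.
\end{equation}

Apply the I-MMSE identity conditionally on $(\D,V)$. For $0<t<t'$, it gives
\begin{equation}\label{eq:area}
H(\sigma\mid\D,V,S_t)=H(\sigma\mid\D,V,S_{t'})+\frac d2\int_t^{t'}\mathsf m_d(u)\,du .
\end{equation}
The guess $\sign\ip{a_i}{S_{t'}}$ differs from $\sigma_i$ with probability tending to $\pi^{-1}\arccos\sqrt{t'/(1+t')}$. By Fano's inequality, $\limsup d^{-1}H(\sigma\mid\D,V,S_{t'})$ therefore tends to zero as $t'\to\infty$.

On the other hand, $V$ and $S_t$ are conditionally independent given $(\D,\sigma)$. This implies $I(\sigma;V\mid\D,S_t)\le I(\sigma;V\mid\D)$, so
\[
H(\sigma\mid\D,V,S_t)\ge H(\sigma\mid\D,S_t)-\theta d-o(d).
\]
Insert this bound, Lemma~\ref{lem:entropy} and \eqref{eq:mmse} into \eqref{eq:area}, using Fatou's lemma on $[t,t']$. Letting $t'\to\infty$ gives
\[
\frac12\int_t^\infty(1-q_u)\,du-\theta\le\frac12\int_t^\infty\min\{1-q_u,1-\rho\}\,du .
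\]
Letting $t\to0$, we conclude that $\int_0^\infty(\rho-q_u)_+\,du\le2\theta$.

By Lemma~\ref{lem:scalar}, $q_u<q$ holds exactly when $u<K(q)/\sqrt{1-q}-1$, and this upper limit is positive exactly when $q>q_*$. Fubini's theorem now gives the stated integral inequality. For $q>q_*$, convexity shows that the integrand is at least $\Delta_{1,0}(q)\ge\Delta_{1,0}'(q_*)(q-q_*)$. The last claim follows with $c_0=2/\sqrt{\Delta_{1,0}'(q_*)}$.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

We keep the notation \eqref{eq:base}. With probability $1-o(1)$,
\begin{equation}\label{eq:good}
\|x_*\|\le2,\qquad\|w\|\le2\sqrt d,\qquad\min_iw_i\ge d^{-1.1},\qquad\|A\|\le3\sqrt d,\qquad\|A^{-1}\|\le d .
\end{equation}
The last bound follows from \cite{Ede}, and the others are elementary Gaussian estimates. Define
\[
M=A^{-1}\operatorname{diag}(w).
\]
Then $x_*=M\sigma$, and $s_{\min}(M)\ge d^{-2}$ on the event \eqref{eq:good} for large $d$. The first $d$ magnitudes thus confine the signal to the known lattice $M\Z^d$.

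\begin{proof}[Proof of Theorem~\ref{thm:main}]
The first $d$ measurements can be generated from $\D=(A,w)$ by adding fresh noise to $w_i^2$. So $\hat x$ can be regarded as an estimator based on $\D$ and the last $m$ measurements. We apply Lemma~\ref{lem:red} with $R=d$ and $\Gamma=d^2$, with $\kappa\le d$ and $Q\ge d^2$ to be chosen, and with
\[
L=\Bigl\lceil\frac{\log(d^2/\eta)}{\log Q}\Bigr\rceil\le2+\frac{\log(1/\eta)}{\log Q}.
\]
Then $D=d^2$, and
\[
\Lambda\le\kappa\log Q+28cd+14\,m\log(1/\eta)\frac{\log d}{\log Q}.
\]

In case 1, take $\kappa=\lfloor d/\log^2d\rfloor$ and $Q=d^{C'}$, where $C'=\max\{2,\lceil C/c\rceil\}$. Then $\Lambda\le42cd+o(d)$. The modulus, the circuit size and $mL$ are polynomial in $\kappa$. By Assumption~\ref{as:poly}, the LWE term in Lemma~\ref{lem:red} is $o(1)$.

In case 2, take $\kappa=\lfloor\sqrt d\rfloor$ and $Q=\lceil\exp(d^{(1-\delta)/2})\rceil$. Then $\Lambda\le28cd+o(d)$, and $Q\le2^{\kappa^{1-\delta/2}}$ for large $d$. By Assumption~\ref{as:sub}, the LWE term is again $o(1)$.

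In both cases, let $V=(\Omega,U)$. Since $\Omega$ is conditionally independent of $X$ given $\D$,
\[
I(X;V\mid\D)=I(X;U\mid\D,\Omega)\le\Lambda\le42cd+o(d).
\]
Lemma~\ref{lem:info} gives $\limsup\E\cor(\tilde x,x_*)\le q_*+c_0\sqrt{42c}$. Lemma~\ref{lem:red} transfers this bound to $\hat x$.
\end{proof}

The remaining proofs use a simple small-ball bound. For fixed $x,x'$ with $\|x\pm x'\|\ge\beta$ and $a\sim N(0,I_d)$, factoring the difference of squares gives
\begin{equation}\label{eq:smallball}
\mathbf P\bigl(|\ip ax^2-\ip a{x'}^2|\le\varepsilon\bigr)\le\sum_\pm\mathbf P\bigl(|\ip a{x\pm x'}|\le\sqrt\varepsilon\bigr)\le\frac{2\sqrt\varepsilon}\beta .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:it}]
For $i\le d$, let $\hat w_i=\sqrt{\max\{y_i,0\}}$. For $\sigma'\in\{\pm1\}^d$, let $\bar x_{\sigma'}=A^{-1}\operatorname{diag}(\hat w)\sigma'$. Return the candidate that minimizes $\max_{j>d}|y_j-\ip{a_j}{\bar x_{\sigma'}}^2|$.

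With probability $1-o(1)$, the bounds \eqref{eq:good} hold, all $|\xi_i|\le\eta\log d$, and all $\|a_j\|^2\le2d$. Then $|\hat w_i-w_i|\le|\xi_i|/w_i\le\eta d^{1.2}$. Consequently, for every $\sigma'$ and every $j>d$,
\[
\|\bar x_{\sigma'}-M\sigma'\|\le\eta d^3,\qquad\|M\sigma'\|\le d^2,\qquad
|\ip{a_j}{\bar x_{\sigma'}}^2-\ip{a_j}{M\sigma'}^2|\le6\eta d^6 .
\]
Comparing with the true signs, we see that the minimizer $\sigma'$ satisfies
\[
|\ip{a_j}{M\sigma'}^2-\ip{a_j}{x_*}^2|\le\eta d^7\qquad\text{for all }j>d .
\]

Condition on $(A,x_*)$ satisfying \eqref{eq:good}. If $\sigma'\ne\pm\sigma$, then $\|M\sigma'\pm x_*\|\ge d^{-2}$. By \eqref{eq:smallball}, each of the $m$ independent inequalities above has probability at most $d^6\sqrt\eta\le\eta^{0.4}$. A union bound over $\sigma'$ gives failure probability at most $2^d\eta^{0.4m}\le2^de^{-0.8d}=o(1)$. So the minimizer is $\pm\sigma$, and the error is at most $\eta d^3$.
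\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sparse}]
Put $c=\varepsilon/100$ and $C'=\lceil C\rceil+2$. Apply Lemma~\ref{lem:red} with no data $\D$, and with
\[
M=k^{-1/2}I_d,\quad R=k,\quad\Gamma=\sqrt k,\quad m=n,\quad L=1,\quad Q=d^{C'},\quad\kappa=\lfloor ck/C'\rfloor .
\]
Then $D=k$ and $\Lambda\le ck\log d+7n\log k\le8ck\log d$. Let $\delta$ be given by Assumption~\ref{as:sub} for $\gamma=1/2$, and take $c_2=\max\{3,2/\delta\}$. Then $Q\le2^{\sqrt\kappa}$ for large $d$, and $2^{\kappa^\delta}$ exceeds every polynomial in $d$. So the LWE term is $o(1)$.

Fix a unit vector $v$, and call $i$ heavy if $v_i^2\ge\varepsilon/(4k)$. There are at most $4k/\varepsilon$ heavy indices. The other indices contribute at most $\sqrt\varepsilon/2$ to $|\ip v{x_*}|$. If the support of $x_*$ contains $J$ heavy indices, these contribute at most $\sqrt{J/k}$. Hence $\ip v{x_*}^2\ge\varepsilon$ forces $J\ge j:=\lceil\varepsilon k/4\rceil$. Since $k\le\sqrt d$, for large $d$ this has probability at most
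\[
\binom kj\Bigl(\frac{4k}{\varepsilon d}\Bigr)^j\le\Bigl(\frac{16ek}{\varepsilon^2d}\Bigr)^j\le\exp\Bigl(-\frac{\varepsilon k\log d}9\Bigr).
\]
The variable $\Omega$ is independent of $x_*$. Conditioning on $\Omega$ and taking a union bound over the values of $U$ gives
\[
\mathbf P\bigl(\cor(\tilde x,x_*)\ge\varepsilon\bigr)\le\exp\Bigl(\bigl(8c-\tfrac\varepsilon9\bigr)k\log d\Bigr)=o(1).
\]
Lemma~\ref{lem:red} now gives the lower bound.

For exhaustive search, return any candidate that fits all measurements to within $\eta\log d$. The true signal does so with probability $1-o(1)$. There are at most $(2d)^k$ candidates, and each one other than $\pm x_*$ is at distance at least $k^{-1/2}$ from $\pm x_*$. Such a candidate matches one noiseless measurement to within $2\eta\log d$ with probability at most $2\sqrt{2k\eta\log d}\le\eta^{1/5}$. This follows from \eqref{eq:smallball} when $\phi(t)=t^2$, and from the bound on the Gaussian density when $\phi(t)=t$. With $\lceil6k/C\rceil$ measurements, the union bound is at most $(2d)^kd^{-6k/5}=o(1)$.
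\end{proof}

\end{document}
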